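\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Random Differences in Two Dimensions]{On Random Differences in the Two-Dimensional Szemer\'edi Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

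\section{Introduction}

For purposes of recurrence and averaging, a sparse random set of integers is expected to serve as well as the set of all integers. Select each positive integer $n$ independently with probability $n^{-\gamma}$. Consider configurations $z,z+nv_1,\dots,z+nv_\ell$ with $n$ selected, and the corresponding $\ell$-linear ergodic averages. The expectation has been confirmed in the following cases.
\begin{enumerate}
\item For $\ell=1$, every $\gamma<1$ is admissible \cite{bosh}, \cite{bourgain}.
\item For arithmetic progressions, the range $\gamma<2^{1-\ell}$ is due to Christ \cite{christ} and to Frantzikinakis, Lesigne and Wierdl \cite{flw1}, who later reached $\gamma<1/(\ell+1)$ \cite{flw2}. For the existence of progressions in dense sets, the exponent was improved to $2/(\ell+1)$ \cite{bdg}, \cite{bg}, \cite{bc}, and for large $\ell$ to $c/\log\log\ell$ by Dahia \cite{dahia}.
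\item For two commuting transformations, $\gamma<\tfrac12$ is admissible \cite{flw1}.
\end{enumerate}

Frantzikinakis \cite{problems} has posed the problem of showing that the random sequence is good for multiple recurrence and convergence of commuting transformations, for all $\gamma<1$ and indeed for still sparser sequences. The exponents in (2) all tend to $0$ as $\ell\to\infty$, and the best two are specific to one dimension. To our knowledge it has been open whether any $\gamma>0$ is admissible for all configurations in the plane at once.

In this paper we show that every $\gamma<\tfrac13$ is. In $\Z^r$ we obtain the range $\gamma<1/(r+1)$, again for configurations of all sizes, but for $r\ge3$ only under an ergodicity hypothesis. The problem of \cite{problems} in its full strength remains open.

In \S\ref{s:example} we give an example which shows that small Fourier coefficients do not by themselves yield the kind of estimate which is needed. The results are stated in \S\ref{s:results}. The proof has three steps. In \S\ref{s:control} the randomness of the gaps within short intervals is used to replace arbitrary functions by dual functions. In \S\ref{s:lines} we show that the value of a dual function at a point of $\Z^2$ can be computed from a few bits attached to each of finitely many lines through that point. This leaves a one-dimensional problem for functions with values in a large alphabet, which is treated in \S\ref{s:alphabet}.

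\section{An Algebraic Obstruction}\label{s:example}

The following example combines Ledrappier's system \cite{ledrappier} with Bose's Sidon set \cite{bose}. It is not used later. Let $q$ be a large power of $2$, let $N=q^2-1$, let $g$ generate $\F_{q^2}^\times$, and let $\chi$ be a nontrivial additive character of $\F_{q^2}$. Set
\[
E=\{n\in\Z/N\Z: g^n+g^{qn}=1\},\qquad f(z_1,z_2)=\chi(g^{z_1+qz_2}).
\]
Then $|E|=q$. The nontrivial Fourier coefficients of the indicator of $E$ are Eisenstein sums, of modulus at most $q^{1/2}$.

\begin{observation}
For all $n\in E$,
\[
f(z_1,z_2)f(z_1+n,z_2)f(z_1,z_2+n)\equiv1,
\]
although each box seminorm $\nn f_U$ on $(\Z/N\Z)^2$, as defined in \S\ref{s:results}, tends to $0$ as $q\to\infty$.
\end{observation}

Indeed, the product equals $\chi\big(g^{z_1+qz_2}(1+g^n+g^{qn})\big)$. The multiplicative derivative of $f$ with increments $h_i(u_i',u_i'')$ is $\chi\big(g^{z_1+qz_2}\prod_i(1+g^{h_ia_i})\big)$, where $a_i=u_i'+qu_i''$. Its mean is $-1/N$ unless $N$ divides some $h_ia_i$. Since $0<|a_i|\le Cq$, this occurs for a proportion $O(1/q)$ of all $h$.

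\section{Results}\label{s:results}

Let $0\le\gamma<1$, and let $\xi_1,\xi_2,\dots$ be independent $\{0,1\}$-valued random variables with $\Pr(\xi_n=1)=n^{-\gamma}$. Write
\[
R=\{n:\xi_n=1\}=\{n_1<n_2<\cdots\}.
\]
A \emph{$\Z^r$-system} is a measure-preserving action $(T^v)_{v\in\Z^r}$ on a standard probability space $(X,\mu)$, and $T^vf=f\circ T^v$. Functions are real-valued. We write $[N]=\{1,\dots,N\}$, and use $\E$ both for expectations and for averages over finite sets.

Tao \cite{taonorm} proved that for all $v_1,\dots,v_\ell\in\Z^r$ and $f_1,\dots,f_\ell\in L^\infty(\mu)$, the right-hand limit in
\begin{equation}\label{eq:main}
\lim_{K\to\infty}\frac1K\sum_{k=1}^K\prod_{j=1}^\ell T^{n_kv_j}f_j
=\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{j=1}^\ell T^{nv_j}f_j
\end{equation}
exists in $L^2(\mu)$. We say that \eqref{eq:main} holds if the left-hand limit also exists in $L^2(\mu)$, and the two are equal.

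\begin{theorem}\label{thm:main}
Let $0\le\gamma<\tfrac13$. Almost surely, \eqref{eq:main} holds for every $\Z^2$-system, every $\ell$, all $v_1,\dots,v_\ell\in\Z^2$ and all $f_1,\dots,f_\ell\in L^\infty(\mu)$.
\end{theorem}

Together with the multiple recurrence theorem and correspondence principle of Furstenberg and Katznelson \cite{fk}, this gives a combinatorial consequence.

\begin{corollary}
Let $0\le\gamma<\tfrac13$. Almost surely, the following holds. If $A\subset\Z^2$ has positive upper Banach density and $P\subset\Z^2$ is finite, then $A$ contains a translate of $nP$ for all $n$ in a subset of $R$ of positive lower relative density.
\end{corollary}

The first step of the proof is valid in all dimensions. Let $U=(u_1,\dots,u_q)$ be a tuple of nonzero vectors in $\Z^r$, repetitions allowed. For bounded functions $c=(c_e)_{e\in\{0,1\}^q}$ define, following Host \cite{host},
\begin{equation}\label{eq:cube}
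[c]_U=\lim_{H_q\to\infty}\E_{h_q\in[H_q]}\cdots\lim_{H_1\to\infty}\E_{h_1\in[H_1]}
\int\prod_eT^{e_1h_1u_1+\dots+e_qh_qu_q}c_e\,d\mu .
\end{equation}
The \emph{box seminorm} $\nn f_U$ is $[c]_U^{1/2^q}$, with all $c_e=f$.

\begin{theorem}\label{thm:control}
Let $r\ge2$ and $0\le\gamma<1/(r+1)$. Almost surely, the following holds in every $\Z^r$-system. Let $\ell\ge2$, let $v_0,\dots,v_\ell\in\Z^r$ be distinct, and let $V=\{v_i-v_j:i\ne j\}$. If $f_0\in L^\infty(\mu)$ satisfies $\nn{f_0}_U=0$ for every tuple $U$ of elements of $V$, then
\[
\lim_{N\to\infty}\ \sup_{|f_1|,\dots,|f_\ell|\le1}\ N^{\gamma-1}\sum_{n\le N}\xi_n\Big|\int\prod_{j=0}^\ell T^{nv_j}f_j\,d\mu\Big|=0 .
\]
\end{theorem}

\begin{theorem}\label{thm:ergodic}
Let $r\ge2$ and $0\le\gamma<1/(r+1)$. Almost surely, \eqref{eq:main} holds in every $\Z^r$-system, for every $\ell\ge2$, all bounded $f_j$, and all distinct nonzero $v_1,\dots,v_\ell$ such that the transformations $T^{v_i}$ and $T^{v_i-v_j}$, $i\ne j$, are ergodic.
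\end{theorem}

We have no reason to think that these ranges of $\gamma$ are optimal. For configurations of three points, and for short arithmetic progressions, the results quoted in the introduction give larger ones.

\section{Preliminaries on Dual Functions}\label{s:dual}

We use the following facts from \cite{host}. The limits \eqref{eq:cube} exist, and $[c]_U$ is the integral of $\bigotimes_ec_e$ against a probability measure on $X^{2^q}$, all of whose marginals are $\mu$. It is unchanged if the $u_i$ and the coordinates of $e$ are permuted together, or if $e_q$ is replaced by $1-e_q$. Moreover $|[c]_U|\le\prod_e\nn{c_e}_U$. Let $\cZ_U$ be the $\sigma$-algebra of sets whose indicator, evaluated at the coordinate $e=0$, agrees almost everywhere with a function of the other coordinates. Then $\nn f_U=0$ if and only if $\E(f|\cZ_U)=0$.

Given $(c_e)_{e\ne0}$, the \emph{dual function} $D_U(c)$ is defined by
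\[
\int c_0\,D_U(c)\,d\mu=[c]_U\quad\text{for all }c_0\in L^\infty .
\]
Let $\cD(U)$ be the set of all $D_U(c)$ with $|c_e|\le1$ for all $e\ne0$. Its elements are bounded by $1$. It contains $0$, and is invariant under $T$ and under change of sign. It increases when $U$ is lengthened, since the new $c_e$ may be taken to be $1$. For the empty tuple, set $\cD(\emptyset)=\{1\}$.

By the facts above, dual functions are $\cZ_U$-measurable. An $L^2$ function orthogonal to $\cD(U)$, when placed at the coordinate $e=0$, is orthogonal to all functions of the other coordinates. Hence
\begin{equation}\label{eq:span}
L^2(\cZ_U)\text{ is the closed linear span of }\cD(U).
\end{equation}

The next lemma is a form of the almost periodicity of dual functions exploited by Tao \cite{taoquant}. It is important that $G_k$ does not depend on $a$, and that the number of terms does not depend on $A$.

\begin{lemma}\label{lemma:ap}
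Let $u$ be an entry of $U$, and let $U'$ be obtained by deleting that entry. Let $D\in\cD(U)$, let $A\subset\Z$ be finite, and let $1/\eps$ be a positive integer. There are random elements $G_k\in\cD(U)$ and $Y_{k,a}\in\cD(U')$, for $k\in[\eps^{-4}]$ and $a\in A$, defined on a finite probability space, such that for every $a\in A$,
\begin{equation}\label{eq:ap}
\E\,\Big\|T^{au}D-\eps^3\sum_kG_kY_{k,a}\Big\|_1\le3\eps .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $u=u_q$. Write $D=D_U(c)$ and $c^*=c_{(0,\dots,0,1)}$. We decompose $c^*$ as in the weak regularity lemma \cite{frieze}. If $\int c'F\,d\mu>\eps$ with $F\in\cD(U)$, then $\norm{c'-\eps F}_2^2\le\norm{c'}_2^2-\eps^2$. Iterating,
\[
c^*=c'+\eps^{-1}\E_{i\in[\eps^{-2}]}F_i,\qquad F_i\in\cD(U),\qquad \sup_{F\in\cD(U)}\Big|\int c'F\,d\mu\Big|\le\eps .
\]
If $|c_0|\le1$ and $c^*$ is replaced by $c'$, then by the symmetry $e_q\mapsto1-e_q$, $[c]_U$ takes the form $\int c'F\,d\mu$ with $F\in\cD(U)$. Therefore the dual function $\tilde D$ obtained by replacing $c^*$ with $c^*-c'$ satisfies $\norm{D-\tilde D}_1\le\eps$.

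For $0\ne e\in\{0,1\}^{q-1}$ let $c^h_e=c_{(e,0)}T^{hu}c_{(e,1)}$. By \eqref{eq:cube} and a shift of the variable $h=h_q$, the function $T^{au}\tilde D$ is the weak limit, as $H\to\infty$, of
\[
\eps^{-1}\E_i\E_{h\in[H]}\;T^{hu}F_i\cdot T^{au}D_{U'}(c^{h-a}).
\]
Apply Mazur's lemma in $L^2(\mu)^A$. It yields a finitely supported probability distribution on tuples $(G,(Y_a)_{a\in A})$, with $G\in\cD(U)$ and $Y_a\in\cD(U')$, such that $\norm{T^{au}\tilde D-\eps^{-1}\E(GY_a)}_2\le\eps$ for all $a\in A$. Replace this expectation by the average of $\eps^{-4}$ independent samples. By the variance bound, the expected additional error is at most $\eps^{-1}\eps^2$.
\end{proof}

\section{Reduction to Dual Functions}\label{s:control}

In this section we prove Theorem~\ref{thm:control}. We may assume that $v_0=0$ and $|f_0|\le1$. Since there are only countably many choices of the $v_j$, we may fix them. Write
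\[
\phi(n)=\int\prod_{j=0}^\ell T^{nv_j}f_j\,d\mu .
\]

We first bound $\phi$ in terms of $f_0$ alone. To do so we arrange many copies of the configuration so that $f_0$ is evaluated at far more points than are the other functions. Words with prescribed letter frequencies play a similar role in constructions for the sum--difference problem; see \cite{katztao}.

Fix a large integer $k$, and let $m=\ell k+1$. Let $\cW\subset\{0,\dots,\ell\}^m$ be the set of words in which $0$ occurs once and every other letter $k$ times. For $w\in\cW$ let $i(w)$ be the position of the letter $0$, and let $w^j$ be the word obtained by changing it to $j$. The set $\cW_j=\{w^j:w\in\cW\}$ has $|\cW|/(k+1)$ elements. For $\zeta\in[-1,1]^{\cW}$ define
\begin{equation}\label{eq:Psi}
\Psi(\zeta)=\max\ \E_{w\in\cW}\ \zeta_w\,\theta_{i(w)}\prod_{j=1}^\ell g_j(w^j),
\end{equation}
the maximum being over all $\theta\in\{\pm1\}^m$ and $g_j:\cW_j\to\{\pm1\}$. By multilinearity, the maximum is the same if values in $[-1,1]$ are allowed. Also $0\le\Psi\le1$, and $\Psi$ is $1$-Lipschitz for the supremum norm. Since $\ell\ge2$ we have $|\cW|\ge m\binom{2k}k\ge mk$, so there are at most $2^{(\ell+1)|\cW|/k}$ choices of $(\theta,g_1,\dots,g_\ell)$.

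For $s\in\Z^m$ and $F:\Z^r\to[-1,1]$ set
\[
P_s(w)=\sum_{i=1}^ms_iv_{w_i},\qquad \psi_F(s)=\Psi\big((F(P_s(w)))_{w\in\cW}\big).
\]
For $x\in X$ let $F_x(v)=f_0(T^vx)$.

\begin{lemma}\label{lemma:words}
If $|f_j|\le1$ for all $j$, then for all $c\in\Z$ and $s\in\Z^m$,
\[
\E_{i\in[m]}|\phi(c+s_i)|\le\int\psi_{F_x}(s)\,d\mu(x).
\]
\end{lemma}

\begin{proof}
Adding $c$ to every $s_i$ adds the same vector to every $P_s(w)$, $w\in\cW$, and so does not change the right-hand side. Thus we may take $c=0$. Let $\theta_i$ be the sign of $\phi(s_i)$. Since $P_s(w^j)=P_s(w)+s_{i(w)}v_j$,
\[
|\phi(s_{i(w)})|=\int f_0(T^{P_s(w)}x)\,\theta_{i(w)}\prod_{j=1}^\ell f_j(T^{P_s(w^j)}x)\,d\mu(x).
\]
Average over $w$, and apply \eqref{eq:Psi} for each $x$.
\end{proof}

For typical $s$ this bound is small.

\begin{lemma}\label{lemma:generic}
If $f_0$ is as in Theorem~\ref{thm:control}, then
\[
\limsup_{L\to\infty}\ \E_{s\in[L]^m}\int\psi_{F_x}(s)\,d\mu(x)\le(\ell+2)k^{-1/2}.
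\]
\end{lemma}

We postpone the proof to the end of the section, and show next that the tuples which occur in $R$ are typical, for all $F$ simultaneously. As in \cite{christ} and \cite{flw2}, this is a comparison of entropy with large deviations. Here the entropy is small because only a small box in $\Z^r$ is involved.

Fix $\beta$ with $\gamma<\beta<1/(r+1)$. For $N=2^t$ let $L=2^{\lfloor\beta t\rfloor}$, and partition $(N,2N]$ into $N/L$ intervals $J=c_J+[L]$. Let $Y_J(F)$ be the average of $\psi_F(s)$ over all $m$-tuples $s$ of distinct elements of $(R\cap J)-c_J$. If $|R\cap J|<m$, let $Y_J(F)=0$.

\begin{lemma}\label{lemma:lln}
Almost surely,
\[
\limsup_{t\to\infty}\ \sup_{F:\Z^r\to[-1,1]}\big(\E_JY_J(F)-\E_{s\in[L]^m}\psi_F(s)\big)\le0 .
\]
\end{lemma}

\begin{proof}
Fix $F$. The law of $(\xi_n)_{n\in J}$ is within $\sum_{n\in J}|n^{-\gamma}-c_J^{-\gamma}|\le L^2/N$, in total variation, of the law of an independent identically distributed family. For such a family, given that at least $m$ integers are selected, a random $m$-tuple of distinct selected integers is uniformly distributed over all $m$-tuples of distinct elements of $J$. Since $0\le\psi_F\le1$, the expectation of $Y_J(F)$ is therefore at most
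\[
\E_{s\in[L]^m}\psi_F(s)+O(m^2/L+L^2/N),
\]
and the error tends to $0$.

The variables $Y_J(F)$ are independent and lie in $[0,1]$. By Hoeffding's inequality, their average exceeds its expectation by $\eps$ with probability at most $e^{-2\eps^2N/L}$. Both terms in the statement depend only on the restriction of $F$ to a box with $O(L^r)$ points, and are $1$-Lipschitz in $F$. So it suffices to consider an $\eps$-net of $\exp(C_\eps L^r)$ functions $F$. Since $L^{r+1}=o(N)$, the union bound and the Borel--Cantelli lemma complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:control}]
Since $\beta>\gamma$, Chernoff's inequality shows that almost surely $|R\cap J|\le2LN^{-\gamma}$ for all $J$, for all large $t$. Suppose that this holds, together with the conclusion of Lemma~\ref{lemma:lln} for every $k$. These events do not refer to any system.

If $|R\cap J|\ge m$, then averaging Lemma~\ref{lemma:words} over tuples gives $\E_{n\in R\cap J}|\phi(n)|\le\int Y_J(F_x)\,d\mu(x)$. Hence
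\[
\sum_{N<n\le2N}\xi_n|\phi(n)|\le\frac{mN}L+2N^{1-\gamma}\int\E_JY_J(F_x)\,d\mu(x).
\]
By Lemmas~\ref{lemma:generic} and \ref{lemma:lln}, the right-hand side is at most $\big(2(\ell+2)k^{-1/2}+o(1)\big)N^{1-\gamma}$. It does not involve $f_1,\dots,f_\ell$. Let $k\to\infty$, and sum over dyadic intervals.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:generic}]
Let $w(0),\dots,w(q)$ be distinct words, $q\ge1$. For each $p\in[q]$ choose a position $i_p$ at which $w(p)$ and $w(0)$ differ, and let $u_p=v_{w(0)_{i_p}}-v_{w(p)_{i_p}}\in V$. We claim that if all $|g_p|\le1$, then
\begin{equation}\label{eq:vdc}
\limsup_{L\to\infty}\Big|\E_{s\in[L]^m}\int\prod_{p=0}^qT^{P_s(w(p))}g_p\,d\mu\Big|\le2\nn{g_0}_{(u_1,\dots,u_q)} .
\end{equation}
The absolute value is at most $\norm{\E_sG_s}_2$, where $G_s=\prod_{p<q}T^{P_s(w(p))-P_s(w(q))}g_p$. For $q=1$, average first over $s_{i_1}$ and use the mean ergodic theorem.

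For $q>1$, let $s^h$ be obtained by adding $h$ to $s_{i_q}$. By van der Corput's inequality,
\[
\limsup_L\norm{\E_sG_s}_2^2\le2\limsup_H\E_{h\in[H]}\limsup_L\Big|\E_s\int G_sG_{s^h}\,d\mu\Big| .
\]
The inner expression is of the form \eqref{eq:vdc}, with $q-1$ in place of $q$ and $g_0T^{hu_q}g_0$ in place of $g_0$. By induction, H\"older's inequality and \eqref{eq:cube}, the right-hand side is at most $4\nn{g_0}_{(u_1,\dots,u_q)}^2$. This proves \eqref{eq:vdc}.

Regard $\zeta_w=f_0(T^{P_s(w)}x)$ as random variables on $[L]^m\times X$. They have mean zero, since $|\int f_0\,d\mu|\le\nn{f_0}_{(v_1)}$. By \eqref{eq:vdc}, the mean of the product of any two or more distinct $\zeta_w$ tends to $0$ as $L\to\infty$. For signs $a_w$ and $\lambda>0$, convexity gives
\[
\exp\Big(\lambda\sum_wa_w\zeta_w\Big)\le\prod_w(\cosh\lambda+a_w\zeta_w\sinh\lambda).
\]
The mean of the right-hand side tends to $(\cosh\lambda)^{|\cW|}\le e^{\lambda^2|\cW|/2}$. Summing over the choices in \eqref{eq:Psi},
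\[
\limsup_L\E\,e^{\lambda|\cW|\Psi(\zeta)}\le2^{(\ell+1)|\cW|/k}e^{\lambda^2|\cW|/2}.
\]
Apply Jensen's inequality, and take $\lambda=k^{-1/2}$.
\end{proof}

\section{Encoding Dual Functions along Lines}\label{s:lines}

From now until \S\ref{s:extensions}, $r=2$. The factors $\cZ_U$ are difficult to describe when the directions in $U$ are linearly dependent; see \cite{austin} for averages in three directions. We need only a much weaker description.

For $u\in\Z^2\setminus\{0\}$ let $\pi_u(z)=\det(u,z)$. This integer labels the line through $z$ in the direction $u$. Let $B_N=[-N,N]^2\cap\Z^2$. A \emph{decoder of length $b$}, for $U$ and $N$, is a map
\[
\Phi:B_N\times\prod_{u\in U}\{0,1\}^b\to[-1,1].
\]
Let $F(x,z)$ be a function on $X\times B_N$. We say that $\Phi$ \emph{reproduces $F$ within $\eps$} if there are maps $\sigma_u:\Z\to\{0,1\}^b$, depending measurably on $x\in X$ and on a point of an auxiliary finite probability space, such that
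\[
\E\int\big|F(x,z)-\Phi\big(z,(\sigma_u(\pi_uz))_{u\in U}\big)\big|\,d\mu(x)\le\eps\quad\text{for every }z\in B_N .
\]
We call $\sigma_u(y)$ the symbol of the line $\pi_u=y$.

\begin{proposition}\label{prop:lines}
For each $U=(u_1,\dots,u_q)$, integer $m\ge1$ and $\eps>0$ there exists $C<\infty$ with the following property. For every $N$ there is a single decoder of length at most $CN^{2q/m}$ which reproduces $D(T^zx)$ within $\eps$, for every $\Z^2$-system and every $D\in\cD(U)$.
\end{proposition}

\begin{proof}
We use induction on $q$. For $q=0$ we have $D=1$, and there is nothing to prove. Let $q\ge1$ and $Q=\lceil N^{1/m}\rceil$. Constants may depend on $U,m,\eps$.

We first join each $z\in B_N$ to a base point by a path $z_0,z_1,\dots,z_I=z$ in $B_{CN}$, with $I\le2m$ independent of $z$, such that:
\begin{enumerate}
\item[(a)] $z_{i+1}-z_i=\alpha_i(z)u^{(i)}$, where $u^{(i)}\in U$ does not depend on $z$, and $\alpha_i$ takes at most $CQ$ values.
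\item[(b)] For each $w\in U$ and $i<I$, once $\pi_wz$ is given there are at most $CQ$ possible values of $\pi_wz_i$.
\item[(c)] Once $\pi_{u_1}z$ is given there are at most $C$ possible values of $z_0$.
\end{enumerate}
Let $u=u_1$. Let $u'$ be an entry of $U$ not parallel to $u$ if there is one, and otherwise any vector not parallel to $u$. Write $z=\rho+au+a'u'$, where $\rho$ belongs to a fixed set of representatives for $\Z^2/(\Z u+\Z u')$. For $0\le j<m$ let $a_j\in[0,Q^j)$ be the residue of $a$ modulo $Q^j$, and let $a_m=a$. Define $a_j'$ likewise. Then $a_{j+1}-a_j$ is a multiple of $Q^j$ of size at most $CQ^{j+1}$, so it takes at most $CQ$ values.

If all entries of $U$ are parallel, take $z_j=\rho+a_ju+a'u'$. Then $\pi_wz_j=\pi_wz$ for all $w\in U$, and $a'$ is determined by $\rho$ and $\pi_uz$. Otherwise take
\[
z_{2j}=\rho+a_ju+a_j'u',\qquad z_{2j+1}=\rho+a_{j+1}u+a_j'u' .
\]
Then $z_0=\rho$. For $j<m$, both displayed points are congruent to $z$ modulo $Q^j$ and have size at most $CQ^{j+1}$, which gives (b). Thus (a), (b), (c) hold in both cases.

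We now show, by induction on $i$, that for every $\eps$ there is a decoder of length at most $CN^{2q/m}$ which reproduces $(x,z)\mapsto D(T^{z_i}x)$ within $\eps$, for all systems and all $D\in\cD(U)$. The case $i=I$ is the proposition. For $i=0$, let the symbol of each line in the direction $u_1$ list the values $D(T^{z_0}x)$, rounded to within $\eps$, at the points $z_0$ permitted by (c).

To pass from $i$ to $i+1$, we may assume that $1/\eps$ is an integer. Apply Lemma~\ref{lemma:ap} to the entry $u^{(i)}$, with $A$ the set of values of $\alpha_i$. Since $T^{z_i}$ preserves $\mu$, for each $z$ the function $D(T^{z_{i+1}}x)$ differs by at most $3\eps$ in mean from
\begin{equation}\label{eq:step}
\eps^3\sum_{k\le\eps^{-4}}G_k(T^{z_i}x)\,Y_{k,\alpha_i(z)}(T^{z_i}x).
\end{equation}
By the induction on $i$, there are symbols from which each $G_k(T^{z_i}x)$ is reproduced within $\eps^2$. By the induction on $q$, there are symbols of length at most $CN^{2(q-1)/m}$ from which each $Y_{k,a}(T^{z'}x)$ is reproduced within $\eps^2$, for all $z'\in B_{CN}$.

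Let the new symbol of the line $\pi_w=y$ consist of its symbols for all the $G_k$, together with the symbols for all the $Y_{k,a}$, $a\in A$, of each of the at most $CQ$ parallel lines permitted by (b). Its length is at most
\[
CN^{2q/m}+CQ^2N^{2(q-1)/m}\le CN^{2q/m}.
\]
The point $z$ determines $z_i$ and $\alpha_i(z)$. The new decoder selects the relevant parts of the symbols, applies the old decoders, forms \eqref{eq:step}, and truncates to $[-1,1]$. It depends neither on the system nor on $D$. Its mean error is at most $3\eps+\eps^{-1}\cdot2\eps^2=5\eps$, and $\eps$ is arbitrary.
\end{proof}

\section{A Bound for Large Alphabets}\label{s:alphabet}

\begin{proposition}\label{prop:alphabet}
Let $0\le\gamma<\tfrac13$, let $\cC\subset\Z$ be finite, and let $M\ge1$ be an integer. There exists $\eta>0$ with the following property. For each large power $N$ of $2$ let $\cA$ be a set with $\log|\cA|\le N^\eta$, and let $t:[MN]\times[N]\times\cA^{\cC}\to[-1,1]$ be a nonrandom function. Set
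\[
Z_N=\max_\sigma\Big|\sum_{n\le N}(\xi_n-n^{-\gamma})\,\frac1N\sum_{y\le MN}t\big(y,n,(\sigma_c(y+cn))_{c\in\cC}\big)\Big|,
\]
the maximum being over all families of maps $\sigma_c:\Z\to\cA$. Then almost surely $Z_N=o(N^{1-\gamma})$.
\end{proposition}

We may assume that $k=|\cC|\ge2$. Constants in this section may depend on $\cC,M,\gamma$. All the integers $y$, $n$, $y+cn$ lie in an interval of length less than $C_0N$. Let $m=20k$ and $Q=(C_0N)^{1/m}$, and choose distinct primes $p_1,\dots,p_m\in[Q,2Q]$. Write
\[
G=\Z/p_1\cdots p_m\Z=H\times W,\qquad H=\prod_{i\le12k}\F_{p_i},\qquad W=\prod_{i>12k}\F_{p_i}.
\]
Then $|G|\asymp N$, $|H|\asymp N^{3/5}$ and $|W|\asymp N^{2/5}$. The interval embeds in $G$. So we may regard $y$ and $n$ as elements of $G$ and the $\sigma_c$ as functions on $G$, extending $t$ by zero.

\begin{lemma}\label{lemma:graph}
Let $\eta$ be sufficiently small. Let $\theta:H\to W$ be any map, write $d(h)=(h,\theta(h))$, and let $(\zeta_h)_{h\in H}$ be independent uniform signs. For $t:G\times G\times\cA^{\cC}\to[-1,1]$ set
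\[
F(\sigma)=\E_{h\in H}\,\zeta_h\,\E_{y\in G}\,t\big(y,d(h),(\sigma_c(y+cd(h)))_{c\in\cC}\big).
\]
Then $\E_\zeta\max_\sigma|F(\sigma)|\le CN^{-\eta}$, uniformly in $\theta$ and $t$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:alphabet}]
By symmetrization, $\E Z_N$ is at most twice the expectation of the same maximum with $\xi_n-n^{-\gamma}$ replaced by $\pm\xi_n$, the signs being independent and uniform. Let $K$ be the largest number of elements of $R\cap[N]$ in one residue class modulo $|H|$. The expected number in each class is at most $1+CN^{1-\gamma}/|H|$, and $N^{1-\gamma}/|H|\ge C^{-1}N^{1/15}$. Therefore $\E K\le CN^{1-\gamma}/|H|$, by Chernoff's inequality.

The set $R\cap[N]$ splits into $K$ parts, each contained in the graph of a map $H\to W$. Apply Lemma~\ref{lemma:graph} to each part, multiplying $t$ by its indicator. This gives
\[
\E Z_N\le C\,\E K\cdot|H|N^{-\eta}\le CN^{1-\gamma-\eta}.
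\]
Changing one $\xi_n$ changes $Z_N$ by at most $M$, so the Efron--Stein inequality gives $\operatorname{Var}Z_N\le CN^{1-\gamma}$. Now apply Chebyshev's inequality and the Borel--Cantelli lemma.
\end{proof}

To prove the lemma we reconstruct a nearly optimal $\sigma$ from far fewer than $|H|$ bits. Reconstruction from a sample is the basis of the Katz--Trevisan bound \cite{kt}, and the Chinese remainder theorem is used for sampling in \cite{flw2}. Here the reconstruction is iterated, one factor of $H$ at a time.

We will use the standard Gumbel coupling. Let $(g_s)_{s\in\cA}$ be independent, with $\Pr(g_s\le x)=\exp(-e^{-x})$. For real $a_s$, the index which maximizes $a_s+g_s$ equals $s$ with probability $e^{a_s}/\sum_{s'}e^{a_{s'}}$. Moreover,
\begin{equation}\label{eq:gumbel}
\Pr\big(\arg\max_s(a_s+g_s)\ne\arg\max_s(a_s'+g_s)\big)\le2\delta,\qquad\delta=\max_s|a_s-a_s'|.
\end{equation}
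Indeed, $s$ maximizes both expressions if $a_s+g_s>a_{s'}+2\delta+g_{s'}$ for all $s'\ne s$. This event has probability at least $e^{-2\delta}e^{a_s}/\sum_{s'}e^{a_{s'}}$, and we may sum over $s$.

\begin{proof}[Proof of Lemma~\ref{lemma:graph}]
After doubling the alphabet and multiplying $t$ by a sign read from one of the symbols, it suffices to bound $\max F$. Let $b=\lceil2N^\eta\rceil\ge\log|\cA|$, and set $\lambda=b^2$ and $J=b^{4m+3}$.

\emph{A fixed point.} Fix $\zeta$. Extend $t$ multilinearly to probability distributions on $\cA$. Then $F(\nu)$ is defined for families of distributions $\nu=(\nu_c(z))_{c\in\cC,z\in G}$. Choose $\nu$ to maximize
\[
F(\nu)+\lambda^{-1}\sum_c\E_{z\in G}\operatorname{Ent}(\nu_c(z)),
\]
where $\operatorname{Ent}$ is Shannon entropy. Then $F(\nu)\ge\max_\sigma F(\sigma)-k/b$.

Let $t_c(z,h;s,(s_{c'})_{c'\ne c})$ denote the value of $t$ at $y=z-cd(h)$ and $d(h)$, with $s$ in the place $c$ and $s_{c'}$ in each other place $c'$. Define
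\[
u_c(z,s)=\E_{h\in H}\,\zeta_h\,t_c\big(z,h;s,(\nu_{c'}(z+(c'-c)d(h)))_{c'\ne c}\big).
\]
For each $c$ we have $F(\nu)=\E_z\sum_s\nu_c(z)(s)u_c(z,s)$, and $u_c$ does not involve $\nu_c$. By the Gibbs variational principle,
\begin{equation}\label{eq:gibbs}
\nu_c(z)(s)\ \text{ is proportional to }\ e^{\lambda u_c(z,s)}.
\end{equation}

\emph{A random forest.} Each node carries an element $c\in\cC$, a set $S\subset[12k]$, and a coset of $G_S=W\times\prod_{i\in S}\F_{p_i}$, called its domain. There is one root for each $c$, with $S=[12k]$ and domain $G$. A node with $|S|<k$ is a leaf.

At any other node choose distinct indices $i(c')\in S$, for $c'\ne c$, by a fixed rule, and draw new independent uniform elements $e_1,\dots,e_J\in H$. For $z$ in the domain put
\[
h_j(z)=e_j-\sum_{c'\ne c}(c'-c)^{-1}z_{i(c')},\qquad z^{j,c'}=z+(c'-c)\,d(h_j(z)).
\]
Here $z_i$ is the component of $z$ in $\F_{p_i}$, regarded as an element of $H$; the inverses exist for large $N$. The components of $z^{j,c'}$ with index $i(c')$, or with index in $[12k]\setminus S$, do not depend on $z$. Thus $z^{j,c'}$ lies in one coset of $G_{S\setminus\{i(c')\}}$. For each pair $(j,c')$ the node has a child, which carries $c'$, the set $S\setminus\{i(c')\}$, and this coset.

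If $z$ is uniform in the domain of the node, then $z^{j,c'}$ is uniform in the domain of the child. Indeed, for $c''\ne c,c'$ the component $i(c'')$ is multiplied by $(c''-c')/(c''-c)\ne0$ and translated. The other components in $S\setminus\{i(c')\}$ are translated by constants. The component in $W$ is translated by an amount which depends only on the component in $H$.

\emph{Reconstruction.} To each node and each $z$ in its domain attach new independent Gumbel variables $(g_s)$. These and the forest are independent of $\zeta$. Define the true symbol at this node to be
\[
\tau(z)=\arg\max_s\big(\lambda u_c(z,s)+g_s\big).
\]
By \eqref{eq:gibbs}, it has distribution $\nu_c(z)$. Define the reconstructed symbol $\hat\tau(z)$ to be $\tau(z)$ at a leaf, and at any other node to be $\arg\max_s(\lambda\hat u(z,s)+g_s)$, where
\[
\hat u(z,s)=\E_{j\in[J]}\,\zeta_{h_j(z)}\,t_c\big(z,h_j(z);s,(\hat\tau(z^{j,c'}))_{c'\ne c}\big)
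\]
and $\hat\tau(z^{j,c'})$ is taken at the child $(j,c')$.

Let $\delta_l$ be the largest possible probability that $\hat\tau(z)\ne\tau(z)$, for $z$ uniform in the domain of a node with $|S|=l$, given the data carried by that node. Thus $\delta_{k-1}=0$. Let $\tilde u$ be defined as $\hat u$ is, but with the true symbols of the children. For fixed $z$ and $s$ it is an average of $J$ independent variables in $[-1,1]$. Each has mean $u_c(z,s)$, because $h_j(z)$ is uniform in $H$ and the children have independent Gumbel variables. Hoeffding's inequality gives
\[
\E\max_s|\tilde u(z,s)-u_c(z,s)|\le C(b/J)^{1/2}.
\]
Since each $z^{j,c'}$ is uniform, $\E\max_s|\hat u-\tilde u|\le2k\delta_{l-1}$. The Gumbel variables at the node are independent of $\hat u$, so by \eqref{eq:gumbel},
\[
\delta_l\le2\lambda\big(C(b/J)^{1/2}+2k\delta_{l-1}\big).
\]
Hence $\delta_{12k}\le C\lambda^m(b/J)^{1/2}=C/b$.

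Let $\sigma$ and $\hat\sigma$ be the families of true and of reconstructed symbols at the roots. Then $\E F(\sigma)=F(\nu)$. Each $y+cd(h)$ is uniform in $G$, so $\E|F(\hat\sigma)-F(\sigma)|\le2k\delta_{12k}$. Thus for each $\zeta$,
\begin{equation}\label{eq:near}
\max F\le\E F(\hat\sigma)+C/b,
\end{equation}
the expectation being over the forest and the Gumbel variables.

\emph{Counting.} Now fix the forest and the Gumbel variables, and let $\zeta$ vary. The family $\hat\sigma$ is determined by the symbols at the leaves and the signs $\zeta_{h_j(z)}$ used at the other nodes. There are at most $CJ^m$ nodes. The domain of a leaf has at most $|W|(2Q)^k\le CN^{9/20}$ points. Any other node uses at most $J(2Q)^k$ signs, since $h_j(z)$ depends on only $k-1$ components of $z$. Therefore $\hat\sigma$ belongs to a set which does not depend on $\zeta$, and whose cardinality has logarithm at most
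\[
CJ^{m+1}bN^{9/20}\le CN^{1/2},
\]
provided that $\eta$ is small enough in terms of $k$. For each member of this set, $F$ is an average of $|H|$ independent signs with coefficients in $[-1,1]$. By Hoeffding's inequality and the union bound,
\[
\E_\zeta F(\hat\sigma)\le C(N^{1/2}/|H|)^{1/2}\le CN^{-1/20}.
\]
Together with \eqref{eq:near}, this proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{s:proof}

By multiplying together the functions which share a vector, removing a factor with $v_j=0$, and adding constant functions if necessary, we may assume that $\ell\ge2$ and that $v_0=0,v_1,\dots,v_\ell$ are distinct. Let $V$ be as in Theorem~\ref{thm:control}, and set
\[
A_N=N^{\gamma-1}\sum_{n\le N}(\xi_n-n^{-\gamma})\prod_{j=1}^\ell T^{nv_j}f_j .
\]
Almost surely $|R\cap[N]|\sim\sum_{n\le N}n^{-\gamma}\sim N^{1-\gamma}/(1-\gamma)$. By summation by parts, the averages with weights $n^{-\gamma}$ converge to the right-hand side of \eqref{eq:main}. Since the $A_N$ are uniformly bounded, it suffices to prove that
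\begin{equation}\label{eq:goal}
\limsup_{N\to\infty}\norm{A_N}_1=0 .
\end{equation}

Let $\cZ$ be the join of the directed family of all $\cZ_U$, with $U$ a tuple of elements of $V$. Suppose that $\E(f_j|\cZ)=0$ for some $j$. Write $\norm{A_N}_1=\int f_0A_N\,d\mu$ with $|f_0|\le1$, and apply Theorem~\ref{thm:control} with the indices $0$ and $j$ interchanged. The contribution of the $\xi_n$ tends to $0$. So does that of the $n^{-\gamma}$, by the case $\gamma=0$ of the same theorem and a dyadic decomposition. Thus we may assume that every $f_j$ is $\cZ$-measurable.

When the other functions are fixed and bounded, the left-hand side of \eqref{eq:goal} is a seminorm in $f_j$ which is $O(\norm{f_j}_1)$. Applying \eqref{eq:span} to one function at a time, we may therefore assume that
\begin{equation}\label{eq:reduced}
f_1,\dots,f_\ell\in\cD(U)\quad\text{for one tuple $U=(u_1,\dots,u_q)$ of elements of $V$.}
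\end{equation}

Choose $e\in\Z^2$ not parallel to any $u\in U$, and let $M=\prod_{u\in U}|\pi_ue|$. If $y=Mi$, then
\[
\pi_u(ie+nv_j)=\frac{\pi_ue}M\,(y+c_{j,u}n),\qquad c_{j,u}=\frac{M\pi_uv_j}{\pi_ue}\in\Z .
\]
Let $\cC$ consist of $0$ and all the $c_{j,u}$. Let $\eta$ be given by Proposition~\ref{prop:alphabet}, and choose $m$ with $2q/m<\eta$. Given $\eps>0$ and a power $N$ of $2$, let $\Phi$ be the decoder of Proposition~\ref{prop:lines} for a box $B_{CN}$ which contains all $ie+nv_j$ with $i,n\in[N]$. Let $\sigma_{j,u}$ be symbols from which it reproduces $f_j(T^zx)$ within $\eps$.

Let $N/2<N'\le N$, and let $\kappa(i,x)$ be the sign of $A_{N'}(T^{ie}x)$. By invariance of $\mu$,
\[
\norm{A_{N'}}_1=(N')^{\gamma-1}\int\sum_{n\le N'}(\xi_n-n^{-\gamma})\,\E_{i\in[N]}\,\kappa(i,x)\prod_{j=1}^\ell f_j(T^{ie+nv_j}x)\,d\mu(x).
\]
Replace each $f_j(T^{ie+nv_j}x)$ by its decoded value. For large $N$ this causes a mean error of at most $C\eps$, where $C$ depends only on $\ell$ and $\gamma$.

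The symbol $\sigma_{j,u}(\pi_u(ie+nv_j))$ is a function of $y+c_{j,u}n$. For each $c\in\cC$, concatenate the symbols with $c_{j,u}=c$ into a single symbol $\sigma_c(y+cn)$. Append $\kappa(i,x)$ and the integer $N'$ to $\sigma_0(y)$. The resulting alphabet satisfies $\log|\cA|\le N^\eta$ for large $N$.

Define $t$ to be $0$ unless $M$ divides $y$ and $n$ is at most the integer stored in $\sigma_0(y)$. In that case let it be the product of the stored sign and the $\ell$ decoded values. This function depends only on $N,\eps,U$ and the $v_j$. With $Z_N$ as in Proposition~\ref{prop:alphabet}, we obtain
\[
\norm{A_{N'}}_1\le C\eps+2N^{\gamma-1}Z_N .
\]
Almost surely $Z_N=o(N^{1-\gamma})$, simultaneously for the countably many choices of $U$, of the $v_j$, and of rational $\eps$. This event does not depend on the system or on the functions. Letting $\eps\to0$ gives \eqref{eq:goal}. \qed

\section{Higher Dimensions}\label{s:extensions}

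\begin{proof}[Proof of Theorem~\ref{thm:ergodic}]
The reduction to \eqref{eq:goal} under the assumption \eqref{eq:reduced} is valid for every $r$. By hypothesis, $T^u$ is ergodic for every $u\in V$. The innermost limit in \eqref{eq:cube} is then a product of two integrals, and is the same for every $u_1\in V$. By symmetry, $[c]_U$ depends only on the length of $U$; compare \cite{frkra}. Thus $f_j\in\cD(v_j,\dots,v_j)$.

Apply Proposition~\ref{prop:lines} to the $\Z^2$-action $(a,a')\mapsto T^{av_j}$, with all directions equal to $(1,0)$. The points $(n,0)$ lie on one line. Hence the whole sequence $(f_j(T^{nv_j}x))_{n\le N}$ is reproduced within $\eps$ from a single symbol of length $CN^{2q/m}$, by a decoder which does not depend on the system.

Concatenate these $\ell$ symbols and the integer $N'$, and let $t$ be the product of the decoded values for $n\le N'$, and $0$ otherwise. Proposition~\ref{prop:alphabet} applies with $\cC=\{0\}$ and $M=1$, since $\gamma<\tfrac13$ and $m$ may be taken large. Using only constant maps $\sigma_0$, we again get $\norm{A_{N'}}_1\le C\eps+2N^{\gamma-1}Z_N$, and \eqref{eq:goal} follows.
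\end{proof}

\begin{remark}
Apart from the range of $\gamma$, the dimension enters \S\ref{s:proof} in one essential way. The lines in a given direction in $\Z^2$ are labelled by a single integer, so that their symbols become functions of $y+cn$. For $r\ge3$ and general systems, this approach would require an analogue of Proposition~\ref{prop:alphabet} for symbols indexed by $\Z^{r-1}$. We have not proved such an estimate.
\end{remark}

\end{document}
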